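# An exact C\*-algebra that embeds in no nuclear C\*-algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kirchberg proved that every separable exact C\*-algebra embeds in a nuclear one. We show in ZFC that separability cannot be dropped: there is an exact C\*-algebra of density character $\aleph_1$ that is not even a quotient of a subalgebra of a nuclear C\*-algebra. We also prove in ZFC that there is no universal exact C\*-algebra of density character $\aleph_1$, answering a question of Farah, Hirshberg and Vignati.

## 1. Introduction

### Previous results

Every quotient of a subalgebra of a nuclear C\*-algebra is exact. Kirchberg proved the converse for separable algebras [K]. He later showed that every separable exact C\*-algebra embeds in $\mathcal O_2$ (see [KP]). Likewise, every separable exact operator system embeds in a nuclear operator system (see [L]).

Whether an arbitrary exact C\*-algebra embeds in a nuclear one has, to my knowledge, remained open. Ozawa [O2] conjectured that a separable exact C\*-algebra lies in a nuclear subalgebra of its injective envelope. Kalantar and Kennedy stated this conjecture for all exact C\*-algebras [KK, Conjecture 1.2] and proved it for reduced C\*-algebras of exact discrete groups.

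An algebra is *$\kappa$-universal* in a class if it belongs to the class, has density character $\kappa$, and contains a copy of every member of density character at most $\kappa$. Thus $\mathcal O_2$ is $\aleph_0$-universal among both nuclear and exact algebras. Write $\mathfrak c=2^{\aleph_0}$.

Farah, Hirshberg and Vignati [FHV] showed by forcing that, consistently, neither class has an $\aleph_1$-universal member. They also excluded $\mathfrak c$-universal members when $\lambda^+<\mathfrak c<2^\lambda$ for some $\lambda$. They asked whether an $\aleph_1$-universal nuclear algebra, or an $\aleph_1$-universal exact algebra, can consistently exist [FHV, Question 6.1].

### New results

All the results below are proved in ZFC.

**Theorem A.** *There is a unital exact C\*-algebra $A$ of density character $\aleph_1$, acting faithfully on a separable Hilbert space, with the following properties.*

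1. *$A$ is not a quotient of a C\*-subalgebra of any nuclear C\*-algebra.*
2. *$A$ has no completely isometric embedding into an exact operator space with the completely bounded approximation property. In particular, it has none into a nuclear operator space or operator system.*

The density $\aleph_1$ is optimal by Kirchberg's theorem. Theorem A disproves the conjecture as stated in [KK]. It does not decide Ozawa's original separable conjecture. We deduce it from a general result.

**Theorem B.** *Let $C$ be a separable unital exact C\*-algebra acting unitally on a separable Hilbert space, and let $M=C''$. There is a unital exact C\*-algebra $A\supseteq C$ of density character at most $\aleph_1$ such that every exact C\*-algebra $N\supseteq A$ admits a completely positive contraction $N\to M$ that is the identity on $C$.*

**Theorem C.** *Let $N$ be an exact C\*-algebra of infinite density character $\kappa$.*

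1. *If $\kappa<\mathfrak c$, some exact C\*-algebra of density character at most $\aleph_1$ does not embed in $N$.*
2. *Some type I C\*-algebra of density character at most $\kappa^{\aleph_0}$ does not embed in $N$.*

*Consequently, there is no $\aleph_n$-universal exact C\*-algebra for $1\le n<\omega$. If $\kappa^{\aleph_0}=\kappa$, there is no $\kappa$-universal nuclear or exact C\*-algebra.*

This settles the exact half of [FHV, Question 6.1]. It excludes an $\aleph_1$-universal nuclear algebra under the Continuum Hypothesis. We do not decide whether one can exist when that hypothesis fails.

### Method

The guiding idea is the *irreversible obstruction* of Farah and Hirshberg [FH]. To destroy an automorphism of the hyperfinite II$_1$ factor, they adjoin a single unitary. This preserves hyperfiniteness. An extension of the automorphism to any larger hyperfinite factor would then produce a second unitary free from the first, which is impossible.

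We replace hyperfiniteness by exactness, and automorphisms by operators outside $M$. Adjoining a unitary that commutes with $C$ preserves exactness. We choose this unitary to act as different free generators on different $C$-invariant subspaces. No exact extension can then supply an operator that connects these subspaces (Proposition 3).

Two such tests detect all operators outside $M$. In place of the diamond principle used in [FH], we distribute the two tests along a Luzin gap. This use of a gap follows Choi, Farah and Ozawa [CFO].

### Conventions and standard facts

We write $\mathbb N=\{1,2,\dots\}$. Tensor products of C\*-algebras are minimal, and $Y_1$ is the closed unit ball of $Y$. We use the following facts; see [BO, §§3.9, 9.4, 10.2 and Appendix B].

* Exactness passes to subalgebras, quotients, finite direct sums, minimal tensor products and closures of directed unions.
* An extension with exact ideal, exact quotient and a completely positive section is exact.
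* Complete contractions into $B(H)$ extend to larger operator spaces. Completely positive contractions into $B(H)$ extend to larger C\*-algebras.
* A complete contraction from a C\*-algebra into $B(H)$ has the form $X^*\pi(\cdot)Z$, where $\pi$ is a representation and $X,Z$ are contractions.

Call a map *factorable* if it is a composition of two complete contractions through a matrix algebra. An operator space $Y$ is *exact* (that is, 1-exact) if some complete isometry $Y\to B(K)$ is a point-norm limit of factorable maps. By the extension theorem, every complete contraction $Y\to B(H)$ is then such a limit. By a theorem of Kirchberg, exact C\*-algebras are exact in this sense.

An operator space is *nuclear* if its identity map is a point-norm limit of factorable maps. It is then exact and has the completely bounded approximation property.

## 2. The obstruction

Let $\Lambda$ be the free group on $s_1,s_2,\dots$, with left regular representation $\lambda$. Choose decreasing finite-index normal subgroups $\Lambda_n$ with trivial intersection. Let $\sigma_n$ be the permutation representation on $L_n=\ell^2(\Lambda/\Lambda_n)$, and let $\operatorname{tr}_n$ be the normalized trace on $B(L_n)$. Then $\operatorname{tr}_n\sigma_n(g)\to0$ for $g\ne1$. Put
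$$L=\bigoplus_nL_n,\qquad \sigma=\bigoplus_n\sigma_n.$$

In this section, fix $j\ne l$ and put $g_i=s_j^is_l^{-i}$ for $i\ge1$. The next two lemmas are variants of arguments of Haagerup–Pisier [HP], Wassermann [W] and Pisier [P].

**Lemma 1.** *For contractions $x_1,\dots,x_d$ in any C\*-algebra,*
$$\Big\|\sum_{i=1}^d x_i\otimes\lambda(g_i)\Big\|\le2\sqrt d .$$

*Proof.* Let $P_i$ and $Q_i$ be the projections onto the spans of the reduced words whose first syllable is exactly $s_j^i$ and $s_l^i$, respectively.

If the first syllable of $g$ is not $s_l^i$, then $s_l^{-i}g$ begins with a nonzero power of $s_l$. So $g_ig$ has first syllable $s_j^i$. Hence
$$\lambda(g_i)=\lambda(g_i)Q_i+P_i\lambda(g_i)(1-Q_i).$$
The $Q_i$ are mutually orthogonal, as are the $P_i$. Each of the two resulting sums therefore has norm at most $\sqrt d$. ∎

**Lemma 2.** *Fix $m$. Let $\psi_n:M_m\to B(L_n)$ be complete contractions, and let $z_1,\dots,z_d\in M_m$ be contractions. Then*
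$$\limsup_n\Big|\sum_{i=1}^d\operatorname{tr}_n\big(\psi_n(z_i)\sigma_n(g_i)^*\big)\Big|\le2\sqrt d .$$

*Proof.* Take a nonprincipal ultrafilter $\mathcal V$ along which the limsup is attained. Put
$$P=\prod_nB(L_n),\qquad J=\{r\in P:\lim_{\mathcal V}\operatorname{tr}_n(r_n^*r_n)=0\}.$$
The limit trace is faithful on $P/J$ and vanishes on $\sigma(g)+J$ for $g\neq1$. Thus $\lambda(g)\mapsto\sigma(g)+J$ extends to an embedding of $C_r^*(\Lambda)$ in $P/J$ (compare [FH, Proposition 6]).

The functional $x\otimes y\mapsto\operatorname{tr}_n(xy^{\mathsf T})$ is a vector state on $B(L_n)\otimes B(L_n)$. Therefore
$$f(z\otimes r)=\lim_{\mathcal V}\operatorname{tr}_n\big(\psi_n(z)r_n^{\mathsf T}\big)$$
defines a functional of norm at most one on $M_m\otimes P$. By Cauchy–Schwarz it vanishes on $M_m\otimes J$, so it descends to $M_m\otimes(P/J)$.

Since $\sigma_n(g)^{\mathsf T}=\sigma_n(g)^*$, the limsup equals
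$$\Big|f\Big(\sum_i z_i\otimes\sigma(g_i)\Big)\Big|\le\Big\|\sum_iz_i\otimes\lambda(g_i)\Big\|\le2\sqrt d.\qquad∎$$

**Proposition 3.** *Let $Y$ be an exact operator space and $\Phi:Y\to B(\mathcal H)$ a complete contraction. Let $a,b$ be unitaries all of whose integer powers lie in $\Phi(Y_1)$. Suppose that $U_n,W_n:L_n\to\mathcal H$ are isometries with*
$$aU_n=U_n\sigma_n(s_j),\qquad bW_n=W_n\sigma_n(s_l),\qquad j\neq l.$$
*Then $\operatorname{tr}_n(U_n^*SW_n)\to0$ for every $S\in\Phi(Y)$.*

*Proof.* We may assume that $S\in\Phi(Y_1)$. Fix $d\in\mathbb N$ and $\gamma>0$. By exactness there is a complete contraction $\psi:M_m\to B(\mathcal H)$ with the following property. For each
$$x\in\{1,S\}\cup\{a^i,b^{-i}:1\le i\le d\}$$
there is a contraction $\hat x\in M_m$ with $\|\psi(\hat x)-x\|\le\gamma$. Write $\psi=X^*\pi(\cdot)Z$ with $X,Z$ contractions.

Suppose $x$ is a unitary in this set and $\zeta$ is a unit vector. The vectors $\pi(\hat x)Z\zeta$ and $Xx\zeta$ have norm at most one, and their inner product has real part at least $1-\gamma$. The same holds for $\pi(\hat x)^*X\zeta$ and $Zx^*\zeta$. Hence
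$$\|\pi(\hat x)Z-Xx\|\le\sqrt{2\gamma},\qquad \|\pi(\hat x)^*X-Zx^*\|\le\sqrt{2\gamma}.\tag{1}$$

Define contractions
$$z_i=\widehat{a^i}\;\hat1^{*}\,\hat S\;\hat1^{*}\,\widehat{b^{-i}}\in M_m.$$
Two applications of (1) give each of the estimates
$$\big\|\pi(\hat1^*\widehat{b^{-i}})Z-Zb^{-i}\big\|\le2\sqrt{2\gamma},\qquad
\big\|\pi(\widehat{a^i}\,\hat1^*)^*X-Xa^{-i}\big\|\le2\sqrt{2\gamma}.$$
Consequently
$$\|\psi(z_i)-a^iSb^{-i}\|\le4\sqrt{2\gamma}+\gamma.$$

The intertwining relations and the trace property give, for every $i$,
$$\operatorname{tr}_n\big(U_n^*a^iSb^{-i}W_n\,\sigma_n(g_i)^*\big)=\operatorname{tr}_n(U_n^*SW_n).$$
Apply Lemma 2 to $\psi_n=U_n^*\psi(\cdot)W_n$ and divide by $d$. We obtain
$$\limsup_n|\operatorname{tr}_n(U_n^*SW_n)|\le\frac2{\sqrt d}+4\sqrt{2\gamma}+\gamma.$$
Since $d$ and $\gamma$ were arbitrary, the limit is zero. ∎

## 3. The construction

Fix $C\subseteq M\subseteq B(H_0)$ as in Theorem B. Put $H=H_0\otimes\ell^2(\mathbb N)$. We identify $C$ and $M$ with their amplifications on $H$ and on tensor products of $H$ with other spaces.

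### Two tests

**Lemma 4.** *There are two sequences $(p_j^0)_j$ and $(p_j^1)_j$ of projections in $M'\cap B(H)$, each summing strongly to $1$, such that every operator commuting with all the $p_j^\varepsilon$ belongs to $M$.*

*Proof.* Choose unitaries $u_j$ generating $M'\cap B(H_0)$, with $u_1=1$ and $u_{2k}=-u_{2k-1}$. Choose $t_j>0$ with $t_{2k}=t_{2k-1}$ and $\sum_j t_j^2=1$. Define isometries $H_0\to H$ by
$$X\xi=\sum_jt_j\xi\otimes\delta_j,\qquad Z\xi=\sum_jt_ju_j\xi\otimes\delta_j.$$
They intertwine the actions of $M$, and $X^*Z=\sum_jt_j^2u_j=0$.

Let $p_j^0$ be the projection onto $H_0\otimes\delta_j$. Put
$$p_1^1=XX^*,\qquad p_2^1=ZZ^*,\qquad p_3^1=1-XX^*-ZZ^*,$$
and $p_j^1=0$ for $j>3$.

Suppose $T$ commutes with all these projections. Then $T=\bigoplus_jT_j$, and there are $R,R'\in B(H_0)$ with $TX=XR$ and $TZ=ZR'$. The first equation gives $T_j=R$ for all $j$. The second gives $Ru_j=u_jR'$. Taking $j=1$ shows that $R=R'$. So $R$ commutes with every $u_j$, and $T=R\otimes1\in M$. ∎

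For $\varepsilon\in\{0,1\}$ define a unitary on $H\otimes L$ by
$$w_\varepsilon=\sum_jp_j^\varepsilon\otimes\sigma(s_j).$$
It commutes with $C$. The algebra $B_\varepsilon=C^*(C,w_\varepsilon)$ is a quotient of $C\otimes C(\mathbb T)$, so it is exact.

### Almost orthogonal copies of the tests

The algebra generated by $B_0$ and $B_1$ need not be exact. We therefore arrange that different copies of the tests overlap only compactly.

Let $(c_r)$ be dense in the unit ball of $C$. By [Ar] there is an increasing sequence of positive compact contractions $e_m$ on $H$ such that $e_m\to1$ strongly and $\|[e_m,c]\|\to0$ for $c\in C$. Let $q_m$ be the projection onto $L_1\oplus\dots\oplus L_m$. Put
$$h_m=e_m\otimes q_m,\qquad h_0=0.$$
The $h_m$ are compact, increase strongly to $1$, and satisfy $\|[h_m,c]\|=\|[e_m,c]\|$.

The square root is a uniform limit of polynomials on $[0,1]$. After replacing $(e_m)$ by a subsequence, we may therefore assume that
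$$\|[(h_m-h_k)^{1/2},c_r]\|\le2^{-k}\qquad(r\le k<m).\tag{2}$$

Put $\mathcal H=H\otimes L\otimes\ell^2(\mathbb N)$. For an infinite set $I\subseteq\mathbb N$ and $m\in I$, let $m^-$ be the preceding element of $I$, or $0$ if there is none. Define
$$f_{I,m}=(h_m-h_{m^-})^{1/2},\qquad V_I\zeta=\sum_{m\in I}f_{I,m}\zeta\otimes\delta_m.$$
Since $\sum_{m\in I}f_{I,m}^2=1$ strongly, $V_I:H\otimes L\to\mathcal H$ is an isometry.

For a unit vector $\xi\in H$, define isometries on $L_n$ by
$$R_{n,\xi}v=\xi\otimes v\in H\otimes L,\qquad \tilde R_{n,\xi}v=\xi\otimes v\otimes\delta_n\in\mathcal H.$$

**Lemma 5.**

1. *$V_Ic-cV_I$ is compact for every $c\in C$.*
2. *If $I\cap J$ is finite, then $V_I^*V_J$ is compact.*
3. *For every unit vector $\xi\in H$, we have $\|V_IR_{n,\xi}-\tilde R_{n,\xi}\|\to0$ as $n\to\infty$ in $I$.*

*Proof.* The components of $V_Ic_r-c_rV_I$ are the compact operators $[f_{I,m},c_r]$. Their norms are summable by (2). Part 1 follows by density.

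Part 2 follows from $V_I^*V_J=\sum_{m\in I\cap J}f_{I,m}f_{J,m}$.

For part 3, let $n\in I$. On the reducing subspace $H\otimes L_n$ we have $h_{n^-}=0$, so $f_{I,n}=e_n^{1/2}\otimes1$ there. Thus
$$\|V_IR_{n,\xi}-\tilde R_{n,\xi}\|^2=2-2\langle e_n^{1/2}\xi,\xi\rangle\longrightarrow0.\qquad∎$$

We use the following ZFC theorem. A proof is given in [CFO, Appendix B].

**Luzin's theorem.** *There are infinite sets $I_\alpha\subseteq\mathbb N$, for $\alpha<\omega_1$, with pairwise finite intersections, and a function $\varepsilon:\omega_1\to\{0,1\}$, such that no set $Z\subseteq\mathbb N$ satisfies both of the following:*

* *$I_\alpha\setminus Z$ is finite whenever $\varepsilon(\alpha)=0$;*
* *$I_\alpha\cap Z$ is finite whenever $\varepsilon(\alpha)=1$.*

Write $V_\alpha=V_{I_\alpha}$. Define unitaries
$$a_\alpha=V_\alpha w_{\varepsilon(\alpha)}V_\alpha^*+(1-V_\alpha V_\alpha^*),$$
and let
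$$A=C^*\big(C,\ a_\alpha:\alpha<\omega_1\big)\subseteq B(\mathcal H).$$
This algebra is unital and has density character at most $\aleph_1$.

**Lemma 6.** *$A$ is exact.*

*Proof.* It suffices to show that $C^*(C,a_\alpha:\alpha\in F)$ is exact for every finite $F\subseteq\omega_1$. Put
$$D=C\oplus\bigoplus_{\alpha\in F}B_{\varepsilon(\alpha)},\qquad Q=1-\sum_{\alpha\in F}V_\alpha V_\alpha^*.$$
The algebra $D$ is exact. Define a completely positive map $\mu:D\to B(\mathcal H)$ by
$$\mu\big(c,(b_\alpha)\big)=QcQ+\sum_{\alpha\in F}V_\alpha b_\alpha V_\alpha^*.$$

Modulo the compact operators $\mathcal K$, Lemma 5 shows that $Q$ and the $V_\alpha V_\alpha^*$ are orthogonal projections that commute with $C$ and sum to $1$. Hence $\mu$ is a unital \*-homomorphism modulo $\mathcal K$. It follows that
$$\tilde D=\{(x,T)\in D\oplus B(\mathcal H):T-\mu(x)\in\mathcal K\}$$
is a C\*-algebra. It has ideal $\mathcal K$, quotient $D$, and the completely positive section $x\mapsto(x,\mu(x))$. So $\tilde D$ is exact, and so is its quotient $\mu(D)+\mathcal K$.

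This quotient contains $C$, because $\mu(c,(c)_\alpha)-c$ is compact. It contains $a_\beta$ for $\beta\in F$: take $b_\beta=w_{\varepsilon(\beta)}$ and all other coordinates equal to $1$. ∎

### Both tests hold in a single limit

Define a unital completely positive map $T_n:B(\mathcal H)\to B(H)$ by compressing to $H\otimes L_n\otimes\delta_n$ and applying $\mathrm{id}\otimes\operatorname{tr}_n$. It is the identity on $C$. For unit vectors $\xi,\eta\in H$,
$$\langle T_n(S)\xi,\eta\rangle=\operatorname{tr}_n(\tilde R_{n,\eta}^*S\tilde R_{n,\xi}).\tag{3}$$

For $\varepsilon\in\{0,1\}$, let $\mathcal J_\varepsilon\subseteq\ell^\infty(\mathbb N)$ be the ideal of sequences that tend to zero along every $I_\alpha$ with $\varepsilon(\alpha)=\varepsilon$.

The ideal $\mathcal J_0+\mathcal J_1$ is proper. Indeed, suppose $1=f_0+f_1$ with $f_\varepsilon\in\mathcal J_\varepsilon$. Then $Z=\{n:|f_0(n)|<1/2\}$ contradicts Luzin's theorem.

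Some character of $\ell^\infty(\mathbb N)$ therefore vanishes on both ideals. It is the limit along an ultrafilter $\mathcal U$. Define
$$E(S)=\lim_{n\to\mathcal U}T_n(S)$$
in the weak operator topology. The map $E:B(\mathcal H)\to B(H)$ is unital and completely positive, and it is the identity on $C$.

**Proposition 7.** *Let $Y$ be an exact operator space. Let $\Phi:Y\to B(\mathcal H)$ be a complete contraction such that $\Phi(Y_1)$ contains every unitary of $A$. Then $E(\Phi(Y))\subseteq M$.*

*Proof.* Fix $S\in\Phi(Y)$, $\varepsilon\in\{0,1\}$, indices $j\neq l$, and unit vectors $\eta\in p_j^\varepsilon H$ and $\xi\in p_l^\varepsilon H$.

Take any $\alpha$ with $\varepsilon(\alpha)=\varepsilon$. Put $U_n=V_\alpha R_{n,\eta}$ and $W_n=V_\alpha R_{n,\xi}$. Since $a_\alpha V_\alpha=V_\alpha w_\varepsilon$, we have
$$a_\alpha U_n=U_n\sigma_n(s_j),\qquad a_\alpha W_n=W_n\sigma_n(s_l).$$
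Proposition 3, with $a=b=a_\alpha$, gives $\operatorname{tr}_n(U_n^*SW_n)\to0$. By Lemma 5(3) and equation (3), $\langle T_n(S)\xi,\eta\rangle\to0$ along $I_\alpha$.

This holds for every such $\alpha$. So the sequence $(\langle T_n(S)\xi,\eta\rangle)_n$ lies in $\mathcal J_\varepsilon$, and $\langle E(S)\xi,\eta\rangle=0$.

We have shown that $p_j^\varepsilon E(S)p_l^\varepsilon=0$ whenever $j\ne l$. Thus $E(S)$ commutes with every $p_j^\varepsilon$, and Lemma 4 gives $E(S)\in M$. ∎

**Proof of Theorem B.** The algebra $A$ is exact by Lemma 6. Given an exact $N\supseteq A$, extend the inclusion $A\subseteq B(\mathcal H)$ to a completely positive contraction $\Phi:N\to B(\mathcal H)$. By Proposition 7, $E\Phi$ is the required map. ∎

## 4. Proof of Theorem A

Let $\Gamma=SL_3(\mathbb Z)$. It is exact, as is every linear group [GHW]. It is not weakly amenable [H], and it contains a copy of $\Lambda$.

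Let $\lambda$ and $\rho$ now denote the left and right regular representations of $\Gamma$. Apply Section 3 to $C=C_r^*(\Gamma)$ on $H_0=\ell^2(\Gamma)$. Then $M$ is the group von Neumann algebra, with canonical trace $\tau$. We regard $M$ as acting on $\ell^2(\Gamma)$.

**Part 1.** Suppose that $N$ is nuclear, $B\subseteq N$ is a C\*-subalgebra, and $q:B\to A$ is a surjective \*-homomorphism. Extend $q$ to a completely positive contraction $\Phi:N\to B(\mathcal H)$. Since $q(B_1)=A_1$, Proposition 7 shows that $\Theta=E\Phi$ maps $N$ into $M$.

The algebra $M$ commutes with $\rho(\Gamma)$. So the map $x\otimes y\mapsto\Theta(x)y$ is contractive on $N\otimes_{\max}C^*(\rho(\Gamma))$, by [BO, Theorem 3.5.3]. Since $N$ is nuclear, it is contractive for the minimal norm.

Take $g_1,\dots,g_d\in\Lambda\subseteq\Gamma$ as in Lemma 1, and choose $x_i\in B_1$ with $q(x_i)=\lambda(g_i)$. Then $\Theta(x_i)=\lambda(g_i)$. Each $\lambda(g_i)\rho(g_i)$ fixes the basis vector at the identity, and $\rho|_\Lambda$ is equivalent to a multiple of the regular representation. Hence
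$$d\le\Big\|\sum_{i=1}^d\lambda(g_i)\rho(g_i)\Big\|\le\Big\|\sum_{i=1}^dx_i\otimes\rho(g_i)\Big\|\le2\sqrt d.$$
This is false for $d=5$, which proves part 1. By Kirchberg's theorem $A$ is not separable, so its density character is exactly $\aleph_1$.

**Part 2.** Suppose that $A\subseteq Y$ completely isometrically, with $Y$ exact. Suppose also that finite-rank maps $F_i:Y\to Y$ converge pointwise to the identity and satisfy $\|F_i\|_{cb}\le K$.

Extend $A\subseteq B(\mathcal H)$ to a complete contraction $\Phi:Y\to B(\mathcal H)$. By Proposition 7, the maps $\psi_i=E\Phi F_i|_C$ take values in $M$. Following Haagerup, put
$$u_i(g)=\tau\big(\psi_i(\lambda(g))\lambda(g)^*\big).$$
Then $u_i\to1$ pointwise. Also $u_i\in\ell^2(\Gamma)$, because $\psi_i$ has finite rank and elements of $M$ have square-summable Fourier coefficients.

Write $\psi_i=KX^*\pi(\cdot)Z$ with $X,Z$ contractions. Then
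$$u_i(gh^{-1})=\langle\psi_i(\lambda(gh^{-1}))\delta_h,\delta_g\rangle
=K\big\langle\pi(\lambda(h))^*Z\delta_h,\ \pi(\lambda(g))^*X\delta_g\big\rangle.$$
So $u_i$ has Herz–Schur multiplier norm at most $K$.

The $\ell^2$-norm dominates the multiplier norm. Truncating the $u_i$ therefore gives finitely supported multipliers of norm at most $K+1$ that converge pointwise to $1$. This says that $\Gamma$ is weakly amenable, a contradiction. ∎

**Remark.** Properties 1 and 2 pass to every C\*-algebra containing $A$. This gives simple examples. Choose a faithful state $\varphi$ on $A$. The reduced free product
$$(A\otimes M_2,\varphi\otimes\operatorname{tr})*(M_2,\operatorname{tr})$$
contains $A$ and has density character $\aleph_1$. It is exact by Dykema's theorem [D]. It is simple by Avitzour's criterion [Av], applied to the Pauli matrices in the two copies of $M_2$.

## 5. Proof of Theorem C

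### Part 1

We combine Theorem B with a property (T) separation argument of the kind used in [O1].

Let $G$ be the inverse image of $Sp_4(\mathbb Z)$ in the universal cover of $Sp_4(\mathbb R)$. It has property (T) and a central element $z$ of infinite order [BHV, §1.7]. It is exact, because it is an extension of a linear group by $\mathbb Z$ and exactness of groups is preserved by extensions [KW].

For $\theta\in\mathbb T$, let $\pi_\theta$ be the representation induced from the character $z\mapsto\theta$ of $\langle z\rangle$. It is weakly contained in the regular representation, so $C_\theta=C^*(\pi_\theta(G))$ is exact. We have $\pi_\theta(z)=\theta1$. The canonical cyclic vector defines a tracial state $\tau_\theta$ on $M_\theta=C_\theta''$. Let $A_\theta\supseteq C_\theta$ be given by Theorem B.

Suppose that there are embeddings $\iota_\theta:A_\theta\to N$ for all $\theta\in\mathbb T$. Theorem B gives completely positive contractions $\Theta_\theta:N\to M_\theta$ such that $\Theta_\theta\iota_\theta$ is the identity on $C_\theta$.

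By property (T), there are a finite set $F\subseteq G$ and $\delta>0$ with the following property. If a positive definite function $\varphi$ satisfies $|\varphi-1|<\delta$ on $F$, then its GNS representation has a nonzero invariant vector.

Since $N^F$ has density character less than $\mathfrak c$, there are $\theta\ne\theta'$ with
$$\|\iota_\theta(\pi_\theta(g))-\iota_{\theta'}(\pi_{\theta'}(g))\|<\delta\qquad(g\in F).$$
Put $\psi=\Theta_\theta\iota_{\theta'}$ and
$$\varphi(g)=\tau_\theta\big(\psi(\pi_{\theta'}(g))\,\pi_\theta(g)^*\big).$$
Then $|\varphi-1|<\delta$ on $F$. The function $\varphi$ is positive definite, because $\psi$ is completely positive and
$$\varphi(h^{-1}g)=\tau_\theta\Big(\pi_\theta(h)\,\psi\big(\pi_{\theta'}(h)^*\pi_{\theta'}(g)\big)\,\pi_\theta(g)^*\Big).$$

However, $\varphi(zg)=\theta'\bar\theta\,\varphi(g)$. So $z$ acts in the GNS representation as the scalar $\theta'\bar\theta\ne1$, and there is no nonzero invariant vector. This contradiction shows that some $A_\theta$ does not embed in $N$. ∎

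### Part 2

Let $K_0=\bigoplus_nB(L_n)\subseteq B(L)$ be the $c_0$-sum. For $j=1,2$ put $D_j=C^*(K_0,\sigma(s_j))$. These are separable type I algebras containing $K_0$ as an ideal.

**Lemma 8.** *No exact C\*-algebra $N$ admits embeddings $\iota_j:D_j\to N$, for $j=1,2$, that agree on $K_0$.*

In particular, separable nuclear C\*-algebras do not have amalgamation. This question is also raised in [FHV, §6].

*Proof.* Suppose such embeddings exist, and let $\iota$ be their common restriction to $K_0$. Extend $\iota^{-1}:\iota(K_0)\to B(L)$ to a completely positive contraction $\Phi:N\to B(L)$.

The algebra $\iota(K_0)$ lies in the multiplicative domain of $\Phi$. So for $x\in D_j$ and $k\in K_0$,
$$\Phi(\iota_j(x))\,k=\Phi(\iota(xk))=xk.$$
Since $K_0$ acts nondegenerately, $\Phi\iota_j$ is the identity on $D_j$.

Apply Proposition 3 with $a=\sigma(s_1)$, $b=\sigma(s_2)$ and $S=1$, taking $U_n=W_n$ to be the inclusion of $L_n$ in $L$. It gives $\operatorname{tr}_n(1)\to0$, which is absurd. ∎

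We now predict all possible embeddings and obstruct each one, as in [FH]. The prediction device is a simple case of Shelah's black box. Compare the results for locally finite groups in [GS].

Let $\Sigma_n$ be the set of \*-homomorphisms $B(L_n)\to N$, and put $\Sigma=\prod_n\Sigma_n$. Since $|N|\le\kappa^{\aleph_0}$, we have $|\Sigma|\le\kappa^{\aleph_0}$. By Lemma 8, for each $\beta=(\beta_n)\in\Sigma$ we can choose $j(\beta)\in\{1,2\}$ such that
$$\text{no embedding }D_{j(\beta)}\to N\text{ restricts to }\beta_n\text{ on }B(L_n)\text{ for every }n.\tag{4}$$

For every $n\ge1$ and every $\nu\in\Sigma_1\times\dots\times\Sigma_{n-1}$, take a copy $L_\nu$ of $L_n$. For $\beta\in\Sigma$, let
$$W_\beta:L\to\bigoplus_\nu L_\nu$$
be the isometry identifying each $L_n$ with $L_{(\beta_1,\dots,\beta_{n-1})}$. Let $B$ be the C\*-algebra generated by the $c_0$-sum $J=\bigoplus_\nu B(L_\nu)$ and all the algebras $W_\beta D_{j(\beta)}W_\beta^*$. Its density character is at most $\kappa^{\aleph_0}$.

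All the generators are block diagonal, so $J$ is an ideal of $B$. Distinct elements of $\Sigma$ share only finitely many initial segments. Thus $B/J$ is generated by mutually orthogonal abelian algebras and is abelian. Hence $B$ is type I, and in particular nuclear.

Suppose that $\iota:B\to N$ is an embedding. Define $\beta\in\Sigma$ recursively by
$$\beta_n=\iota|_{B(L_{(\beta_1,\dots,\beta_{n-1})})}.$$
Then $x\mapsto\iota(W_\beta xW_\beta^*)$ is an embedding of $D_{j(\beta)}$ that contradicts (4). This proves part 2.

### The consequences

If $\kappa^{\aleph_0}=\kappa$, part 2 excludes $\kappa$-universal algebras in both the nuclear and the exact class.

Now let $1\le n<\omega$. If $\aleph_n<\mathfrak c$, part 1 excludes an $\aleph_n$-universal exact algebra. Otherwise Hausdorff's formula gives $\aleph_n^{\aleph_0}=\max(\aleph_n,\mathfrak c)=\aleph_n$, and part 2 applies. ∎
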